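\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sW}{{\mathsf W}}
\newcommand{\sw}{{\mathsf w}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

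\begin{document}

\title[Modularity in arbitrary signature]{Modularity of Elliptic Curves\\ over Fields of Arbitrary Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove modularity, over an arbitrary number field, for elliptic curves that are isogenous to their conjugates over a totally real subfield and have large mod $3$ image. No condition on the image is needed for curves with totally real $j$-invariant, or for $\Q$-curves.
\end{abstract}
\maketitle

\part{Introduction}

\section{Summary of Results}

Elliptic curves over $\Q$ are modular \cite{Wiles}, \cite{TW}, \cite{BCDT}, and Freitas, Le Hung and Siksek \cite{FLS} showed that the same holds over real quadratic fields. Such theorems rest on modularity lifting, which needs Galois representations attached to automorphic forms and so restricts the ground field severely. In this paper we prove a modularity theorem in which the ground field is arbitrary.

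Let $E$ be an elliptic curve over a number field $L$. We call $E$ \textbf{modular} if it has complex multiplication, or if there is a cuspidal automorphic representation $\Pi$ of $\GL_2(\A_L)$, cohomological for trivial coefficients, such that $\mathrm{L}(E,s)$ and $\mathrm{L}(\Pi,s-\frac12)$ have the same Euler factors at all but finitely many places. For totally real $L$ this agrees with the definition in \cite{FLS}, by local--global compatibility. If $F\subseteq L$, we call $E$ an \textbf{$F$-curve} if it is isogenous over $\overline{\Q}$ to each of its $G_F$-conjugates.

\begin{thm}\label{thm:main}
Let $L$ be any number field, $F$ a totally real subfield, and $E/L$ an $F$-curve. Suppose that at least one of the following holds:
\begin{enumerate}
\item[(a)] $j(E)\in F$;
\item[(b)] $F=\Q$;
\item[(c)] $\rb_{E,3}(G_L)$ contains $\SL_2(\F_3)$.
\end{enumerate}
Then $E$ is modular over $L$ and over every finite extension of $L$.
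\end{thm}

The main theorem of \cite{FLS} is case (a) with $L=F$ quadratic. That theorem has been extended to totally real cubic fields \cite{DNS}, to totally real quartic fields not containing $\sqrt5$ \cite{Box}, and to all but finitely many totally real quintic fields \cite{IIY}. Imaginary quadratic fields are treated in \cite{OAI}, which builds on \cite{AKT} and \cite{CN}. Modularity passes up solvable Galois extensions by Langlands \cite{Langlands}, and from $\Q$ to totally real fields by Dieulefait \cite{Dieulefait}. The field $L$ in Theorem~\ref{thm:main} need not lie in any solvable extension of a totally real field.

The proof has two steps. The first takes place over totally real fields.

\begin{thm}\label{thm:real}
Let $E$ be as in Theorem~\ref{thm:main}, without complex multiplication. There is a non-CM Hilbert newform $\pi$ over $F$ of parallel weight $2$ such that
\begin{enumerate}
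\item[(i)] $\rho_{\pi}\vert_{G_L}$ is a twist of $\rho_{E,3}$ by a character of finite order;
\item[(ii)] $\rho_\pi\vert_{G_K}$ is modular for every finite totally real extension $K/F$.
\end{enumerate}
Here $\rho_\pi$ is one of the $3$-adic representations attached to $\pi$.
\end{thm}

For case (a) we use the family of curves and the chain of congruences introduced in \cite{OAI}. We only have to check that they can be used without leaving totally real fields (Section~\ref{sec:switch}). The second step is analytic, and occupies most of the paper.

\begin{thm}\label{thm:bc}
Let $\pi$ be a non-CM Hilbert newform of parallel weight $2$ over a totally real field $F$, satisfying (ii) above. For every finite extension $L/F$ there is a cuspidal automorphic representation of $\GL_2(\A_L)$ which is the local base change of $\pi$ at every place, except possibly above the places where $\pi$ is supercuspidal.
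\end{thm}

Theorem~\ref{thm:main} follows from these two theorems by twisting.

We sketch the proof of Theorem~\ref{thm:bc}. Automorphy over $L$ amounts to the invariance of a Whittaker series under the Weyl element. We add up these series over all fields of degree $n$, and write the total as a sum of orbital integrals on the space of triples (matrix, column, row). The Weyl element acts by Fourier transform in the column and the row. Base change in degrees less than $n$ implies that the total is invariant under Fourier transform in the matrix (Section~\ref{sec:sum}). The two transforms commute, and the second does not respect the signature of the characteristic polynomial. This carries the required identity from totally real fields to all fields, for a restricted class of Whittaker functions. In Sections~\ref{sec:realplaces} and~\ref{sec:converse} we show that this class is large enough.

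The space of triples is that of Jacquet and Rallis \cite{JR}. Its partial Fourier transforms were studied by Zhang \cite{Zhang}. Our descent from $n$ to $n-1$ is a global version of the local induction in Beuzart-Plessis' proof of the Jacquet--Rallis fundamental lemma \cite{BP}. Section~\ref{sec:converse} adapts the proofs of the converse theorems in \cite{JL} and \cite{CPS}.

Theorem~\ref{thm:main} falls short of the modularity of all elliptic curves over all number fields. Section~\ref{sec:further} says what is missing.

\part{Totally Real Fields}

\section{Modularity Lifting}

We use the following case of a theorem of Breuil and Diamond \cite[Th\'eor\`eme 3.2.2]{BD}. As in \cite[Section 2]{FLS}, one applies their theorem with the determinant and the local types of $\rho$ itself.

\begin{thm}\label{thm:lift}
Let $K$ be totally real and let $\ell\ne 2,5$ be prime. Let $\rho:G_K\to\GL_2(\overline{\Q}_\ell)$ be attached to an abelian variety of $\GL_2$-type over $K$. If $\rb$ is modular and $\rb\vert_{G_{K(\zeta_\ell)}}$ is absolutely irreducible, then $\rho$ is modular.
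\end{thm}

\section{Modularity Switching}\label{sec:switch}

Let $E$ be an elliptic curve over a number field $K$, and let $n\ge 3$ be odd. In \cite[Sections 3 and 4]{OAI} one finds a smooth proper family of curves $C_t$, over a non-empty open subset of the $t$-line over $K$, with these properties.
\begin{itemize}
\item $C_t$ is a $\mu_n$-cover of a quadratic twist $B_t$ of $E$. It has an involution $\iota$, defined over $K$, which inverts $\mu_n$ and lifts $-1$ on $B_t$.
\item $\mathrm{H}_1(C_t,\Z)$ is free of rank $2$ over the group ring $\Z[\mu_n]$.
\item In a suitable basis, the geometric monodromy contains an upper and a lower unipotent matrix with off-diagonal entries $\pm(2-u-u^{-1})$, where $u$ generates $\mu_n$.
\end{itemize}

\begin{prop}\label{prop:switch}
Elliptic curves over totally real fields are modular.
\end{prop}
\begin{proof}
Let $E/K$ be such a curve, without CM. By Serre's open image theorem there is a prime $p\ge7$ with $\rb_{E,p}(G_K)\supseteq\SL_2(\F_p)$. This persists over abelian extensions. Put $n=3p$. By solvable descent we may assume that $K$ contains $\zeta_n+\zeta_n^{-1}$, so that $u+u^{-1}$ is defined over $K$. By Hilbert's irreducibility theorem, choose $t\in K$ such that the image of $G_{K(\zeta_{5n})}$ on the $5n$-torsion of the Jacobian $J$ of $C_t$ contains the geometric monodromy.

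Let $\ell$ be an odd prime and let $\OO$ be the ring of integers of $\Q_\ell(\zeta_n)$. Put $H=T_\ell J\otimes\OO$ and $R=\OO[u+u^{-1}]$, and let $H^-$ be the $(-1)$-eigenspace of $\iota$. We claim that $H$ has an $\OO[\mu_n]$-basis lying in $H^-$. Above a maximal ideal of $R$ there are either two maximal ideals of $\OO[\mu_n]$, which $\iota$ interchanges, or only the one containing $u-1$. In the first case the claim is clear. In the second it follows from Nakayama's lemma, as $\iota=-1$ on $H/(u-1)H$.

Thus $H^-$ is free of rank $2$ over $R$. Each character $\eta$ of $\mu_n$ gives a representation $\rho_\eta=H^-\otimes_{R,\eta}\OO$ of $G_K$, and congruent characters give congruent representations. As $\ell$ varies, $\rho_\eta$ runs through the compatible system of a factor of $J$ of $\GL_2$-type. If $\ell\in\{3,5,p\}$ and $\eta$ has non-trivial reduction, the two unipotent matrices show that $\rb_\eta\vert_{G_{K(\zeta_\ell)}}$ is absolutely irreducible.

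Let $\eta_3$ and $\eta_p$ have orders $3$ and $p$. Then $\rho_{\eta_3}$ comes from an elliptic curve, which is modular by \cite[Theorem 3]{FLS} applied at $5$. We apply Theorem~\ref{thm:lift} with $\ell=p$, $3$, $p$ in turn, and find that $\rho_{\eta_3\eta_p}$, $\rho_{\eta_p}$ and $\rho_1$ are modular. The last of these comes from $B_t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:real}}

In case (a), $E$ is a quadratic twist of a curve over $F$, and we apply Proposition~\ref{prop:switch}.

In general, Ribet's construction \cite[Section 6]{Ribet}, which works over any number field, gives an abelian variety of $\GL_2$-type over $F$ that is geometrically isogenous to a power of $E$. Let $\rho$ be one of its $3$-adic representations. It is totally odd. It agrees with $\rho_{E,3}$ on an open subgroup, and is absolutely irreducible on every open subgroup. Hence $\rho\vert_{G_L}$ is a finite order twist of $\rho_{E,3}$. Moreover $\rho(G_F)$ normalizes $\mathfrak{sl}_2(\Q_3)$, so its projective image lies in $\PGL_2(\Q_3)$. We must show that $\rho\vert_{G_K}$ is modular for each totally real $K\supseteq F$. In case (b) this follows from \cite{Ribet}, \cite{KW} and \cite{Dieulefait}.

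In case (c), $G_L$ fixes exactly one point of the tree of $\PGL_2(\Q_3)$, and this point is a vertex. The compact group $G_F$ fixes some point, hence that vertex. So the projective image of $\rb$ lies between $A_4$ and $\PGL_2(\F_3)\cong S_4$. Products of two complex conjugations generate a non-trivial normal subgroup of this image, which therefore contains the Klein four-group. All such products lie in $G_{K(\zeta_3)}$, so $\rb\vert_{G_{K(\zeta_3)}}$ is absolutely irreducible. Finally $\rb\vert_{G_K}$ is modular by Langlands--Tunnell \cite{Langlands}, \cite{Tunnell}, and Theorem~\ref{thm:lift} applies. \qed

\part{Changing the Signature}

\section{Background on Kirillov Models}

Let $\pi$ be as in Theorem~\ref{thm:bc}, normalized to be unitary, with central character $\omega$. \emph{Until Section~\ref{sec:finish} we assume that no $\pi_v$ is supercuspidal.} Fix a non-trivial character $\psi$ of $\A_F/F$. Fourier transforms are taken with self-dual measures, and $\cS$ denotes a Schwartz--Bruhat space. For the standard facts in this section see \cite{JL}, and \cite{Jacquet} for smooth vectors at infinity.

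For a local field $k$ put $\St=C^\infty(\PP^1(k))/\C$. Over $\mathbb{R}$ this is the discrete series of weight $2$, and over $\C$ it is the base change of that representation. Call a place $v$ of $F$ \textbf{special} if $\pi_v=\St\otimes\mu$, and in that case put $\alpha_v=\mu|\cdot|^{1/2}$ and $\beta_v=\mu|\cdot|^{-1/2}$. The real places are special, with $\mu=1$. At the other places $\pi_v$ is induced from characters $\alpha_v$, $\beta_v$, which are unitary \cite{Blasius}. The $\alpha_v$ are not the components of a Hecke character, and we never need them to be.

Let $A$ be an \'etale algebra over $k=F_v$. We compose $\alpha$, $\beta$, $\mu$, $\omega$ with the norm, and $\psi$ with the trace. Let $\cK(A)$ be the Kirillov model of the base change of $\pi_v$ to $\GL_2(A)$. It is a space of functions on $A^\times$. Put $\sw=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\phi\in\cS(A^2)$ define
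\[
K_\phi(\nu)=|\nu|^{1/2}\int_{A^\times}\phi(a,\nu/a)\,\alpha(a)\beta(\nu/a)\,d^\times a .
\]
The $K_\phi$ are the Kirillov functions of the representation induced from $(\alpha,\beta)$. We have $\sw K_\phi=K_{\widehat\phi}$, where $\widehat\phi$ is the Fourier transform for the pairing $\psi(ab'+a'b)$.

If $v$ is not special, the $K_\phi$ make up $\cK(A)$. If $v$ is special, then
\begin{equation}\label{eqn:bdry}
\mu(\nu)^{-1}K_\phi(\nu)=\int_A\phi(a,\nu/a)\,da
\end{equation}
extends continuously to $A$. When $A$ is a field, its value at $0$ is the projection of the induced representation onto its one-dimensional quotient. Thus, for any $A$, the space $\cK(A)$ consists of those $K_\phi$ for which \eqref{eqn:bdry} vanishes on $A\setminus A^\times$.

Now let $A$ be an \'etale $F$-algebra, and let $\Pi_A$ be the restricted tensor product of the $\cK(A\otimes F_v)$. For $W\in\Pi_A$ put
\[
\Lambda(W)=\sum_{\nu\in A^\times}W(\nu).
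\]
This functional is invariant under upper triangular matrices in $\GL_2(A)$. We call $A$ \textbf{good} if $\Pi_K$ is cuspidal automorphic for each factor $K$ of $A$. In that case
\begin{equation}\label{eqn:vor}
\Lambda(\sw W)=\Lambda(W)
\end{equation}
for all $W$. By hypothesis and local--global compatibility, totally real algebras are good. Our aim is to show that all are.

\section{Orbital Integrals}

Let $\fX_n$ be the space of triples $x=(X,y,z)$, with $X$ an $n\times n$ matrix, $y$ a column and $z$ a row. The group $\GL_n$ acts by $gx=(gXg^{-1},gy,zg^{-1})$, preserving the form
\[
\langle x,x'\rangle=\tr(XX')+zy'+z'y.
\]
Let $\sF$ be the Fourier transform in $X$, and $\sW$ the Fourier transform in $(y,z)$. They commute with each other and with $\GL_n$.

The invariants of $x$ are the polynomials $P=\det(T-X)$ and $m=z\adj(T-X)y$. Let $\fB_n$ be the affine space of pairs $b=(P,m)$, with $P$ monic of degree $n$ and $\deg m<n$. Let $R^+(x)$ be the matrix with columns $X^iy$, and $R^-(x)$ the matrix with rows $zX^i$, for $0\le i<n$. Put $\Delta^\pm=\det R^\pm$. The product $\Delta=\Delta^+\Delta^-$ is, up to sign, the resultant of $P$ and $m$. If $\Delta(b)\ne0$ then the fibre over $b$ is a single free orbit, containing a unique point $x_b$ with $R^+(x_b)=1$. For such $b$, and $\Phi\in\cS(\fX_n(k))$ with $k=F_v$, define
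\[
O(b,\Phi)=|\Delta(b)|^{1/2}\int_{\GL_n(k)}\Phi(gx_b)\,\alpha(\Delta^+(gx_b))\,\beta(\Delta^-(gx_b))\,dg .
\]
At finite places $\GL_n(\OO_v)$ has volume $1$. For $n=0$ all these spaces are points, and $O(b,\Phi)=\Phi$.

\subsection{Separable polynomials}
Let $P$ be separable, and write $A=k[T]/(P)=k[\theta]$. We use $\nu=m(\theta)/P'(\theta)\in A$ as a coordinate in place of $m$, and put $W_{P,\Phi}(\nu)=O((P,m),\Phi)$.

\begin{lem}\label{lem:kir}
There is $\phi\in\cS(A^2)$, depending continuously on $\Phi$ and on the generator $\theta$ of $A$, such that $W_{P,\Phi}=K_\phi$ and $W_{P,\sW\Phi}=K_{\widehat\phi}$.
\end{lem}
\begin{proof}
Identify $k^n$ with $A$ using the powers of $\theta$, and identify $A$ with its dual using the trace. The triple $(\theta,a,a')$ has $\nu=aa'$, $\Delta^+=N(a)$ and $\Delta^-=\disc(P)N(a')$. Integrating first over $A^\times\subset\GL_n(k)$, we get $W_{P,\Phi}=K_\phi$ with
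\[
\phi(a,a')=|\disc P|^{1/2}\beta(\disc P)\int_{\GL_n(k)/A^\times}\Phi(g(\theta,a,a'))\,(\alpha\beta^{-1})(\det g)\,dg .
\]
Here $g$ runs over a measurable set of representatives with $g^{\pm1}$ polynomially bounded in terms of $g\theta g^{-1}$. Such a set exists because the orbit of $\theta$ is closed, and it also serves for nearby generators. So the integral converges in $\cS(A^2)$, locally uniformly in $\theta$. The statement about $\sW$ holds for each $g$ separately.
\end{proof}

Call $\Phi$ \textbf{admissible} if $W_{P,\Phi}\in\cK(A)$ for every separable $P$. This is automatic unless $v$ is special. For special $v$, Lemma~\ref{lem:kir} and \eqref{eqn:bdry} show that $\widetilde O=\mu(\Delta)^{-1}O$ extends continuously to all $(P,m)$ with $P$ separable. Then $\Phi$ is admissible if and only if this extension vanishes where $\Delta=0$. So the admissible functions form a closed subspace, which is stable under multiplication by functions of $b$.

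\begin{lem}\label{lem:onto}
Let $v$ be finite and $P$ separable. Every element of $\cK(A)$ equals $W_{P,\Phi}$ for some admissible $\Phi$.
\end{lem}
\begin{proof}
Write the element as $K_\phi$, and take $\Phi=1_\Omega(X)\phi(y,z)$ for a small compact open neighbourhood $\Omega$ of $\theta$. Every $X\in\Omega$ is $g\theta'g^{-1}$ with $g$ near $1$ and $\theta'\in A$ near $\theta$. Hence for the characteristic polynomial of each such $\theta'$ we obtain a multiple of $K_\phi$, and for $\theta'=\theta$ the multiple is non-zero.
\end{proof}

\subsection{Slices}
Fix $t\ne0$, and let $e$ be the last standard basis vector. Write
\[
X=\begin{pmatrix}X_1&y_1\\ z_1&d\end{pmatrix}=(x_1,d),\qquad x_1=(X_1,y_1,z_1)\in\fX_{n-1}.
\]
The invariants $b$ of $x=(X,e,te^{\mathsf T})$ are related to the invariants $b_1$ of $x_1$ by
\begin{equation}\label{eqn:euclid}
m=tP_1,\qquad P=(T-d)P_1-m_1 .
\end{equation}
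So the pairs $(b_1,d)$ correspond bijectively to the points of $\fB_n$ with $zy=t$. With $\epsilon=(-1)^{n-1}$ we have $\Delta^+(x)=\epsilon\Delta^+(x_1)$ and $\Delta^-(x)=\epsilon t^n\Delta^-(x_1)$.

The quadric $Z_t=\{\zeta=(y,z):zy=t\}$ is $\GL_n/\GL_{n-1}$. Choose $g_\zeta$ taking $(e,te^{\mathsf T})$ to $\zeta$, measurably in $\zeta$ and with $g_\zeta^{\pm1}$ polynomially bounded. Unless we say otherwise, the columns of $g_\zeta$ are an orthonormal basis of $\ker z$ (a basis of $\ker z\cap\OO_v^n$ if $v$ is finite), followed by $y$. Put
\[
\Phi_t(X)=|t|^{n/2}\beta(t)^n\omega(\epsilon)\int_{Z_t}\Phi(g_\zeta Xg_\zeta^{-1},\zeta)\,(\alpha\beta^{-1})(\det g_\zeta)\,d\zeta .
\]
This is a Schwartz function. We call $\Phi_{t,d}(x_1)=\Phi_t(x_1,d)$ a \textbf{slice} of $\Phi$. Integration in stages gives
\begin{equation}\label{eqn:slice}
O(b,\Phi)=O(b_1,\Phi_{t,d}).
\end{equation}
The function $(\sF\Phi)_t$ is the Fourier transform of $\Phi_t$, and $\tr(XX')=\langle x_1,x_1'\rangle+dd'$. Therefore
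\begin{equation}\label{eqn:fslice}
(\sF\Phi)_{t,d}=\int_k\psi(dd')\,\sF\sW\Phi_{t,d'}\;\mathrm{d}d' .
\end{equation}
If all the data are unramified, $t$ is a unit and $\Phi$ is the characteristic function of the integral points, then $\Phi_t$ is the characteristic function of the integral matrices.

\begin{lem}\label{lem:adm}
If $\Phi$ is admissible, so are $\sW\Phi$, the slices $\Phi_{t,d}$, and $\sF\Phi$.
\end{lem}
\begin{proof}
We may assume that $v$ is special. The first claim holds because $\cK(A)$ is stable under $\sw$.

Let $b_1$ have $P_1$ separable and $\Delta(b_1)=0$. For all but finitely many $d$, the polynomial $P$ in \eqref{eqn:euclid} is separable, and then $\widetilde O(b_1,\Phi_{t,d})=0$ by \eqref{eqn:slice}. By continuity this holds for all $d$.

For $\sF$ we use induction on $n$. By \eqref{eqn:fslice}, the slices of $\sF\Phi$ are admissible. Let $P$ be separable and let $m$ be divisible by an irreducible factor $Q$ of $P$. We must show that $\widetilde O((P,m),\sF\Phi)=0$. If $Q\ne P$, we may assume by continuity that $m$ is separable of degree $n-1$, and then we apply \eqref{eqn:slice}.

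If $Q=P$ then $m=0$. For any separable $P$, the value $\widetilde O((P,0),\Phi)$ is a non-zero multiple of the usual orbital integral, at $\theta$, of the function $f(X)=\int\Phi(X,y,0)\,dy$. So all regular semisimple orbital integrals of $f$ vanish. The same is then true of $\widehat f$, because the Fourier transform of such an orbital integral is represented by a locally integrable invariant function (Harish-Chandra \cite{HC1}, \cite{HC2}). This gives the claim.
\end{proof}

\section{A Summation Formula}\label{sec:sum}

For $\Phi=\bigotimes\Phi_v\in\cS(\fX_n(\A_F))$ put
\[
I_n(\Phi)=\sum_{b\in\fB_n(F),\ \Delta(b)\ne0}\ \prod_vO(b,\Phi_v).
\]

\begin{lem}\label{lem:conv}
The sum converges absolutely and is continuous in $\Phi$.
\end{lem}
\begin{proof}
We have $g=R^+(gx_b)$ and $g^{-1}=R^-(x_b)^{-1}R^-(gx_b)$, where $\det R^-(x_b)=\Delta(b)$. So at each place $g^{\pm1}$ is bounded by a polynomial in $\|gx_b\|$ and $|\Delta(b)|^{-1}$. In particular, almost all the local factors equal $1$.

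Fix the finite part of $\Phi$. Then $b$ is confined to a lattice, on which $\prod_v\max(1,|\Delta(b)|_v^{-1})$ is polynomially bounded in $\|b\|_\infty$ by the product formula. Balls in $\GL_n$ have polynomial volume growth. Hence, for every $N$, the term indexed by $b$ is at most $(1+\|b\|_\infty)^{-N}$ times a Schwartz seminorm of $\Phi_\infty$.
\end{proof}

Call $\Phi$ admissible if each $\Phi_v$ is. For admissible $\Phi$ and separable $P$, the terms of $I_n(\Phi)$ with this $P$ add up to $\Lambda(W)$, where $W=\bigotimes W_{P,\Phi_v}$. By Lemma~\ref{lem:kir}, the corresponding terms of $I_n(\sW\Phi)$ add up to $\Lambda(\sw W)$. Hence:
\begin{equation}\label{eqn:star}
\parbox{0.85\textwidth}{if $\Phi$ is admissible, and every $P\in F[T]$ occurring in its support is separable with $F[T]/(P)$ good, then $I_n(\sW\Phi)=I_n(\Phi)$.}
\end{equation}

\emph{From now until the end of Section~\ref{sec:converse}, we fix $L/F$ of degree $n$, and assume that all extensions of $F$ of smaller degree are good.}

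We avoid degenerate terms by using an auxiliary place. Let $J_r$ be the $r\times r$ matrix with ones just above and below the diagonal, and zeros elsewhere. It has distinct eigenvalues, and $e$ is a cyclic vector for it. Choose an odd finite place $v_0$ that splits completely in $L$, at which $\pi$ and $\psi$ are unramified, and modulo which each $J_r$ with $r\le n$ has distinct eigenvalues lying in the residue field. There are infinitely many such places. Let $\varpi$ be a uniformizer. For signs $\delta$, $\delta'$ put $x_\delta=(J_r,\delta e,\delta e^{\mathsf T})$, and let
\[
\Psi_{\delta,\delta'}(x)=\psi(\varpi^{-1}\langle x_{\delta'},x\rangle)\cdot 1_{\varpi^{-1}x_\delta+\fX_r(\OO_{v_0})}(x).
\]
Let $\cP_r$ be the set of scalar multiples of these four functions. They have the following properties.
\begin{itemize}
\item On their support, $P$ is separable and $zy\ne0$ (for $r\ge1$).
\item $\sW\Psi_{\delta,\delta'}$ is a multiple of $\Psi_{-\delta',\delta}$.
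\item Their slices lie in $\cP_{r-1}$. Indeed, on the support we may choose $g_\zeta$ to be a scalar times a matrix congruent to $1$ modulo $\varpi$. Conjugation by such a matrix fixes the $X$-factor of $\Psi_{\delta,\delta'}$, since that factor is a multiple of $\psi(\frac12\tr X^2)$ on its support.
\item $O(b,\Psi_{1,1})\ne0$ for every $b$ in the image of the support. Indeed, on the support $\Psi_{1,1}$ is a multiple of the invariant function $\psi(\frac12\langle x,x\rangle)$, and $|\Delta^\pm|$ are non-zero constants.
\end{itemize}

\begin{prop}\label{prop:sum}
Let $r\le n$, and let $\Phi\in\cS(\fX_r(\A_F))$ be admissible with $\Phi_{v_0}\in\cP_r$. Then $I_r(\sF\Phi)=I_r(\Phi)$.
\end{prop}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Neither sum has terms with $zy=0$. By \eqref{eqn:slice}, \eqref{eqn:fslice} and Poisson summation in $d$ (justified by Lemma~\ref{lem:conv}),
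\[
I_r(\Phi)=\sum_{t\in F^\times}\sum_{d\in F}I_{r-1}(\Phi_{t,d}),\qquad
I_r(\sF\Phi)=\sum_{t\in F^\times}\sum_{d\in F}I_{r-1}(\sF\sW\Phi_{t,d}).
\]
By Lemma~\ref{lem:adm}, both $\Phi_{t,d}$ and $\sW\Phi_{t,d}$ are admissible. Their $v_0$-components lie in $\cP_{r-1}$. Since $r-1<n$, statement \eqref{eqn:star} gives $I_{r-1}(\Phi_{t,d})=I_{r-1}(\sW\Phi_{t,d})$. By induction this equals $I_{r-1}(\sF\sW\Phi_{t,d})$.
\end{proof}

By weak approximation, choose a generator $\theta$ of $L$ whose minimal polynomial $P$ is $v_0$-adically so close to the characteristic polynomial of $\varpi^{-1}J_n$ that
\[
W_0:=W_{P,\Psi_{1,1}}\ne0 .
\]
Let $v$ be a real place. Consider the admissible $\Phi_v$ such that, on the support of $\sF\Phi_v$, the matrix $X$ has distinct real eigenvalues. Let $U_v\subseteq\cK(L\otimes F_v)$ be the space of their functions $W_{P,\Phi_v}$. Below, $W'$ always denotes an arbitrary vector in the part of $\Pi_L$ at the finite places not above $v_0$.

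\begin{prop}\label{prop:U}
The identity \eqref{eqn:vor} holds for $W=W_\infty\otimes W_0\otimes W'$ whenever $W_\infty\in\bigotimes_{v\mid\infty}U_v$.
\end{prop}
\begin{proof}
We may assume that $W$ is a pure tensor. By Lemma~\ref{lem:onto}, it comes from an admissible $\Phi$ with $\Phi_{v_0}=\Psi_{1,1}$ and with real components as above. Only totally real algebras occur in the support of $\sF\Phi$. So Proposition~\ref{prop:sum} and \eqref{eqn:star} give
\[
I_n(\Phi)=I_n(\sF\Phi)=I_n(\sW\sF\Phi)=I_n(\sF\sW\Phi)=I_n(\sW\Phi).
\]
At one finite place other than $v_0$, we may restrict $\Phi$ to those $X$ whose characteristic polynomial lies in a small neighbourhood of $P$. This operation commutes with $\sW$. As the neighbourhood shrinks, Lemma~\ref{lem:conv} shows that the two ends of the display tend to $\Lambda(W)$ and $\Lambda(\sw W)$.
\end{proof}

\section{The Real Places}\label{sec:realplaces}

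Fix a real place $v$ of $F$ and put $A=L\otimes F_v$. Let $\chi$ be a unitary character of $A^\times$ times $|\cdot|^\sigma$, with $\sigma$ real, and write $\re\chi=\sigma$. For $W\in\cK(A)$ put
\[
M(\chi,W)=\int_{A^\times}W(\nu)\chi(\nu)\,d^\times\nu .
\]
This converges absolutely for $\re\chi>-1$. The function $s\mapsto M(\chi|\cdot|^s,W)$ is meromorphic. In each vertical strip it has finitely many poles and decreases rapidly.

At a complex place $w$ write $\chi_w(\nu)=\nu^{a_w}\bar\nu^{b_w}$, with $a_w-b_w\in\Z$. Define
\[
c(\chi)=\prod_{w\text{ complex}}\frac{\Gamma(1+a_w)}{\Gamma(-b_w)},\qquad M^\flat(\chi,W)=\frac{M(\chi,W)}{c(\chi)} .
\]
We regard these as meromorphic functions along the line $\chi|\cdot|^s$. Up to sign, each factor of $c$ is symmetric in $a_w$ and $b_w$. So $c$ has no poles with $\re\chi\ge0$.

\begin{lem}\label{lem:nonvan}
If $0\le\re\chi\le\frac12$, there is $W\in U_v$ such that $M^\flat(\chi|\cdot|^s,W)$ does not have a zero at $s=0$.
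\end{lem}
\begin{proof}
Suppose not. We first move $\chi$ to characters of high frequency.

Multiplying $\Phi$ by $zf(X)y$, for $f\in\C[T]$, multiplies $W_{P,\Phi}$ by $\Tr(f(\theta)\nu)$. It acts on $\sF\Phi$ by a differential operator, so it does not enlarge the support of $\sF\Phi$. Hence $U_v$ is stable under multiplication by $\nu_w$ and $\bar\nu_w$. It is also stable under $\sw$, and so under the $\sw$-conjugates of these operators. At a complex place, these conjugates are multiples of $\nu_w\partial_{\nu_w}^2$ and $\bar\nu_w\partial_{\bar\nu_w}^2$. Integration by parts gives
\begin{align*}
M^\flat(\chi,\nu_wW)&=(1+a_w)\,M^\flat(\chi\nu_w,W),\\
M^\flat(\chi,\bar\nu_w\partial_{\bar\nu_w}^2W)&=(1-b_w)\,M^\flat(\chi\bar\nu_w^{-1},W).
\end{align*}
So the vanishing passes from $\chi$ to $\chi\cdot(\nu_w/\bar\nu_w)^k$ for every $k\ge0$, provided that $a_w\notin\Z_{<0}$ and $b_w\notin\Z_{>0}$. As $0\le\re(a_w+b_w)\le1$, this proviso holds either as it stands or with $\nu_w$ and $\bar\nu_w$ interchanged. Thus there is a character $\tau=\prod_{w\text{ complex}}(\nu_w/\bar\nu_w)^{\pm1}$ such that
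\begin{equation}\label{eqn:van}
M(\chi\tau^k,W)=0\qquad\text{for all $k\ge0$ and $W\in U_v$.}
\end{equation}

Near $x_0=(\theta,1,1)$, the eigenvalues $\theta_i$ of $X$ and the numbers $\nu_i=zE_i(X)y$ are smooth invariant functions of $x$. Here the $E_i$ are the spectral projectors of $X$. Write $\tau^{-1}=\exp(\sqrt{-1}\sum h_i\log\nu_i)$. Then $h_i=0$ if $\theta_i$ is real, and $h_i=\pm\sqrt{-1}$ otherwise, with opposite signs for conjugate eigenvalues. Consider the real function
\[
f(x)=\sum_i\eta_i\theta_i+\sum_ih_i\log\nu_i ,
\]
where the $\eta_i$ are real and agree for conjugate eigenvalues. Let $Y$ be its gradient in $X$ at $x_0$, with respect to the trace form. This is a real matrix. The first variation of $E_i$ is
\[
\delta E_i=\sum_{j\ne i}\frac{E_j\,\delta X\,E_i+E_i\,\delta X\,E_j}{\theta_i-\theta_j},
\]
so in the eigenbasis of $\theta$ we have
\[
Y_{ii}=\eta_i,\qquad Y_{ij}=\frac{h_i-h_j}{\theta_i-\theta_j}\quad(i\ne j).
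\]
The diagonal block belonging to a conjugate pair is $\left(\begin{smallmatrix}\eta&r\\r&\eta\end{smallmatrix}\right)$, with $r$ real and non-zero. Take the $\eta_i$ belonging to different places far apart. The eigenvalues of $Y$ are then close to those of its diagonal blocks, and so they are \emph{real and distinct}.

Let $\Phi_k=\Phi_0\exp(\sqrt{-1}\,kf)$, where $\Phi_0\ge0$ is a bump function with small support around $x_0$. It is admissible, since $\Delta\ne0$ on its support. By construction $|M(\chi\tau^k,W_{P,\Phi_k})|$ is a non-zero constant, independent of $k$.

By non-stationary phase, $\sF\Phi_k$ is $O(k^{-N})$ for every $N$, in every Schwartz seminorm, outside the region where $X/k$ is close to a fixed non-zero real multiple of $Y$. Choose a smooth function of the characteristic polynomial of $X/k$ that equals $1$ on this region and is compactly supported among polynomials with distinct real roots. Multiply $\sF\Phi_k$ by it and apply $\sF^{-1}=\sF^3$. By Lemma~\ref{lem:adm} the result $\Phi_k'$ is admissible, so $W_{P,\Phi'_k}\in U_v$.

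Now $\Phi_k'-\Phi_k\to0$. Also $|M(\chi\tau^k,W)|\le\int|W\chi|\,d^\times\nu$, and the right side is a continuous seminorm on $\cK(A)$. Hence $M(\chi\tau^k,W_{P,\Phi_k'})\ne0$ for large $k$, contradicting \eqref{eqn:van}.
\end{proof}

\section{A Converse Theorem}\label{sec:converse}

In this section, $u=\bigotimes_{w\mid\infty}u_w$ denotes a pure tensor in the archimedean part of $\Pi_L$. At each complex place we fix a function on $\PP^1(\C)$ representing $u_w$. We say that $u$ vanishes near a point of $\PP^1(L)$ if each of these functions does. No condition is imposed at real places.

If $u_w\in C_c^\infty(\C^\times)$, its Kirillov function is $|\nu|\widehat{u}_w(\nu)$. By Tate's local functional equation, the Mellin transform of this function is $\Gamma(1+a_w)/\Gamma(-b_w)$ times an entire function. So if $u$ vanishes near $0$ and $\infty$, then $M^\flat(\chi,u)$ is holomorphic for $\re\chi>-1$.

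\begin{lem}\label{lem:flat}
If $u$ vanishes near $0$ and $\infty$, then \eqref{eqn:vor} holds for $u\otimes W_0\otimes W'$.
\end{lem}
\begin{proof}
For $W\in\Pi_L$ and an idele $t$, put $h_W(t)=\sum_{\nu\in L^\times}W(\nu t)$. This decreases rapidly as $|t|\to\infty$. For a Hecke character $\chi$ with $\re\chi>\frac12$, its Mellin transform is the absolutely convergent integral $\Xi(\chi,W)=\int_{\A_L^\times}W\chi$.

Let $W$ be as in Proposition~\ref{prop:U}. Translating $W'$, we find
\begin{equation}\label{eqn:theta}
h_W(t)=\omega(t)\,h_{\sw W}(t^{-1})
\end{equation}
for all $t$ with trivial components above $v_0$ and $\infty$. Such $t$ are dense in the idele class group, so \eqref{eqn:theta} holds for all $t$. Therefore $\Xi(\chi,W)$ is entire, is bounded in vertical strips, and equals $\Xi(\omega^{-1}\chi^{-1},\sw W)$.

For $V=u\otimes W_0\otimes W'$ we have
\begin{equation}\label{eqn:ratio}
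\Xi(\chi,V)=\Xi(\chi,W)\,\frac{M(\chi,u)}{M(\chi,W_\infty)}=\Xi(\chi,W)\,\frac{M^\flat(\chi,u)}{M^\flat(\chi,W_\infty)} .
\end{equation}
By Lemma~\ref{lem:nonvan}, $\Xi(\chi,V)$ is meromorphic and has no poles with $0\le\re\chi\le\frac12$, hence none with $\re\chi\ge0$. The same applies to $\sw V$, since each $U_v$ is stable under $\sw$. The local functional equations at infinity give $\Xi(\chi,V)=\Xi(\omega^{-1}\chi^{-1},\sw V)$. So $\Xi(\chi,V)$ is entire.

By \eqref{eqn:ratio}, in every vertical strip $\Xi(\chi|\cdot|^s,V)$ is a quotient of bounded holomorphic functions. It follows that in a fixed strip it is $O(\exp(e^{\varepsilon|s|}))$ for every $\varepsilon>0$. By Phragm\'en--Lindel\"of it decreases rapidly in strips. Mellin inversion, applied to each character of the norm one idele classes, gives \eqref{eqn:theta} for $V$. Now put $t=1$.
\end{proof}

\begin{prop}\label{prop:good}
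The field $L$ is good.
\end{prop}
\begin{proof}
Let $K_0\subset\GL_2(L\otimes F_{v_0})$ be a principal congruence subgroup of positive level that fixes $W_0$. Put $\Gamma=\GL_2(L)\cap K_0$. This group is dense in $\GL_2(L\otimes_\Q\mathbb{R})$. Let $V=u\otimes W_0\otimes W'$ and $\gamma\in\Gamma$. We claim that
\begin{equation}\label{eqn:inv}
\Lambda(\gamma V)=\Lambda(V)\quad\text{if both $u$ and $\gamma u$ vanish near $\infty$.}
\end{equation}
After translating $V$ by an upper unipotent element of $\Gamma$, and adjusting $\gamma$, we may assume that $u$ also vanishes near $0$. Write $\gamma=\gamma_1\gamma_2$ in $\Gamma$, with $\gamma_1$ upper triangular and $\gamma_2$ lower unipotent. Then $\gamma_2u$ vanishes near $0$ and $\infty$. Since $\sw\gamma_2\sw^{-1}$ is upper triangular, Lemma~\ref{lem:flat} gives
\[
\Lambda(\gamma V)=\Lambda(\gamma_2V)=\Lambda(\sw\gamma_2V)=\Lambda(\sw V)=\Lambda(V).
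\]

Fix $V\ne0$ with $u$ vanishing near $\infty$. Let $g\in\GL_2(\A_L)$ have trivial components above $v_0$. Choose $\gamma\in\Gamma$ so that $\gamma gu$ vanishes near $\infty$, and put $\varphi(g)=\Lambda(\gamma gV)$. By \eqref{eqn:inv}, $\varphi$ is well defined and left $\Gamma$-invariant. By weak approximation it extends to a smooth function on $\GL_2(L)\backslash\GL_2(\A_L)/K_0$. It is non-zero, because on upper triangular $g$ it is given by the Whittaker series of $V$.

At each complex place, $gu$ vanishes on a disc in $\PP^1(\C)$ of radius $\gg\|g\|^{-C}$. So $\gamma$ can be chosen with height polynomial in $\|g\|$. As Whittaker series have moderate growth, so does $\varphi$. Some projection of $\varphi$ onto a type of the maximal compact subgroup at infinity is therefore a non-zero automorphic form. We obtain an irreducible automorphic representation $\Pi$ that agrees with $\Pi_L$ at the finite places not above $v_0$, and has the same central and infinitesimal characters at infinity.

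Suppose that $\Pi$ is not cuspidal. Then it is a constituent of a representation induced from two Hecke characters. By the infinitesimal character, these are algebraic after a twist by $|\cdot|^{1/2}$. Hence $\rho_\pi\vert_{G_L}$ is reducible, which is impossible as $\pi$ does not have CM.

So $\Pi$ is cuspidal. Its archimedean components are then unitary and generic, with the central and infinitesimal characters of $\St$, and so they equal $\St$. Finally, we repeat the whole argument with a different auxiliary place. Strong multiplicity one gives $\Pi\cong\Pi_L$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bc}}\label{sec:finish}

If $\pi$ has no supercuspidal component, the theorem follows from Proposition~\ref{prop:good} by induction on $[L:F]$.

In general, let $S$ be the set of supercuspidal places. For $v\in S$, let $r_v$ be the least length of a tower of cyclic extensions of $F_v$, each of prime degree, over which $\pi_v$ is no longer supercuspidal. We use induction on $r=\sum r_v$, allowing $F$ to vary.

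Choose one $v\in S$, and let $\ell$ be the degree of the first step in such a shortest tower. Consider the totally real cyclic extensions $F_j/F$ of degree $\ell$ that induce this step at $v$, are inert at the other places of $S$, and are linearly disjoint from $L$. By the Grunwald--Wang theorem, each place outside $S$ splits in infinitely many of them. The base change of $\pi$ to $F_j$ satisfies the hypotheses of the theorem, with smaller $r$. So it has a base change $\Pi_j$ to $LF_j$. By strong multiplicity one, $\Pi_i$ and $\Pi_j$ have the same base change to $LF_iF_j$.

Ramakrishnan's descent criterion \cite[Proposition 3.6.1]{Ramakrishnan} says that such a compatible family, over infinitely many cyclic extensions of the same prime degree, comes from a single cuspidal representation $\Pi$ of $\GL_2(\A_L)$, with finitely many exceptions. Given a place of $F$ outside $S$, choose a non-exceptional $F_j$ in which it splits. This shows that $\Pi$ has the required components above that place. \qed

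\part{Further Directions}

\section{Consequences and Remaining Cases}\label{sec:further}

Let $E$ be as in Theorem~\ref{thm:main}; for instance, any elliptic curve over a real quadratic field. By Brauer's induction theorem, $\mathrm{L}(E\otimes\sigma,s)$ has a meromorphic continuation to $\C$ for every Artin representation $\sigma$ of $G_L$.

There are three things we have not proved. First, for general $L$ we have not compared local components above the places where $\pi$ is supercuspidal. Second, $F$-curves satisfying none of (a), (b), (c) are not covered, although for these Theorem~\ref{thm:bc} reduces the problem to totally real fields. Third, we say nothing about curves that are not $F$-curves for any totally real $F$. The method needs the characters $\alpha_v$, $\beta_v$ to be independent of the matrix $X$, so it does not apply to a family in which the $j$-invariant varies with the field.

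\end{document}
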